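# Non-existence of exponentially long-lived quantum memories in two-dimensional spin systems at positive temperature

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how long a two-dimensional quantum spin system can store a qubit while in contact with a heat bath. The Hamiltonian has bounded finite-range interactions and is otherwise arbitrary. In particular, its terms need not commute. The dynamics is generated by a Lindblad operator that preserves the Gibbs state and couples to every spin.

We show that on an $L\times L$ lattice, at any positive temperature, the stored qubit is lost after a time $\exp(C\log^4L)$, for every encoding and every decoder. Hence no such system has a memory time of order $\exp(L^\eta)$ with $\eta>0$.

In the first part we use Lieb-Robinson bounds to factorize the Gibbs weight, and we deduce that operators which satisfy the equilibrium condition locally almost commute. In the second part we show that the dynamics drives every state to one whose square root satisfies this condition.

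# 1 Introduction

## 1.1 Introduction

Whether an open system can protect information without outside intervention is a basic question in quantum information theory and statistical mechanics. For a classical bit the answer is positive already in two dimensions, where a cold ferromagnet keeps the sign of its magnetization for an exponentially long time.

To pose the quantum question, one encodes a qubit into a lattice of linear size $L$, couples the lattice to a bath, and later applies a decoding channel. We call the system *self-correcting* if, at some fixed positive temperature, the qubit can be recovered up to times $\exp(L^\eta)$ for some $\eta>0$. See [5, 7] for this requirement and its variants. The four-dimensional toric code is self-correcting [1, 11], and a three-dimensional memory was constructed recently [3].

In two dimensions self-correction is believed to be impossible. Bravyi and Terhal [4] and Kay and Colbeck [16] showed that stabilizer codes have a bounded energy barrier. Related obstructions for commuting projectors were found in [12, 13, 19]. Relaxation rates independent of $L$ were proved for the toric code [2] and for Kitaev's quantum double models [20]. These arguments rely on commuting interactions or on the Pauli group. To our knowledge, no subexponential bound on the memory time was known for a general two-dimensional Hamiltonian.

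We prove such a bound. We do not assume a spectral gap, frustration-freeness, translation invariance or decay of correlations. The bound is quasi-polynomial in $L$, so it excludes self-correction as defined above. It does not exclude a memory time that grows like a power of $L$, and that question remains open.

We use the Hamiltonian case of an estimate in the work of Nachtergaele, Vershynina and Zagrebnov [21, 22]. There a Lieb-Robinson bound is turned into a comparison between the dynamics of two nested volumes. For finite-range interactions the comparison holds with an arbitrarily large decay rate. This lets it absorb any loss that is exponential in the length of a boundary, and in two dimensions we can arrange that the losses are of this kind. We also use the dissipation function through which these works establish complete positivity.

Several other ideas are borrowed. The division of the lattice into two families of strips is from [4]. Lemma 1 applies quasi-adiabatic continuation [14] to make a perturbation analytic, in the spirit of Kishimoto's entire cocycles [17]. The recursion in Lemma 3 is a form of nested dissection [15]. Bergamaschi, Chen and Vazirani [6] showed that small entropy production implies an approximate equilibrium condition; we derive a version of this from Kosaki's variational formula [18]. Passing from single spins to products by a frequency cutoff follows Chen and Rouzé [9].

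## 1.2 Summary of the main results

Let $H$ be a Hamiltonian on $\{1,\dots,L\}^2$ as in Section 2.1. We attach a reference qubit that does not evolve. The joint state at time $t$ is $\omega_t$, and $\omega_t^{\mathsf T}$ is its partial transpose on the reference qubit. The condition on the bath is Assumption 1 in Section 4.1. It is satisfied by Davies generators [10] and by the quasi-local generators of Chen, Kastoryano and Gilyén [8].

**Theorem 1.** *Suppose Assumption 1 holds. There is a constant $C$, independent of $L$, such that for every initial state $\omega_0$ and every $t\ge\exp(C\log^4L)$,*
$$\|\omega_t^{\mathsf T}\|_1\le1+C/L. \tag{1.1}$$
*Consequently, encoding a qubit by any channel, waiting for such a time $t$, and decoding by any channel gives entanglement fidelity at most $\frac12+C/L$.*

The constant depends only on the parameters $q,m_0,J,K$ introduced below. Fidelity $\frac12$ is what one obtains by measuring the qubit and storing the classical outcome.

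In Section 3.2 we factorize $e^{-zH}$ into a unitary, a product over cells of side $O(\log L)$, three layers of local invertible operators, and a factor close to the identity. In Section 3.3 we deduce that locally thermal operators almost commute. In Section 4.2 we estimate the entropy production, and in Section 4.3 we prove Theorem 1.

# 2 Preliminaries

## 2.1 Quantum systems

Let $\Lambda=\{1,\dots,L\}^2$, $L\ge3$, with the maximum metric. Each site carries at most $m_0$ spins, each of dimension at most $q$. The algebra of observables is $\mathcal A$. A *plaquette* is a set $\{x_1,x_1+1\}\times\{x_2,x_2+1\}\subset\Lambda$. The Hamiltonian is a sum of self-adjoint plaquette terms,
$$H=\sum_Z\Phi(Z),\qquad\|\Phi(Z)\|\le J.$$
Every bounded finite-range interaction takes this form after grouping sites. Periodic boundary conditions are included by folding the torus in both directions.

We absorb the inverse temperature into $H$ and take $J\ge1$. We write
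$$\rho=\frac{e^{-H}}{\operatorname{Tr}e^{-H}},\qquad\tau_t(b)=e^{itH}be^{-itH},\qquad\pi(b)=e^{H/2}be^{-H/2}.$$
The operator, trace and Hilbert-Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$, and $|X|^2=X^*X$. The letter $C$ denotes constants independent of $L$. Since Theorem 1 is trivial for bounded $L$, we assume that $L$ is large.

## 2.2 Lieb-Robinson bounds

Let $H'$ be any sum of plaquette terms of norm at most $J$, with dynamics $\tau'_t$. We use the following case of the Lieb-Robinson bound of [21] and [22, Section 3.3]. For every $\mu>0$ there are $C_\mu,v_\mu\ge1$, depending only on $\mu$ and $J$, such that
$$\|[\tau'_t(a),b]\|\le C_\mu\|a\|\|b\|e^{v_\mu|t|-\mu r}$$
whenever $a$ and $b$ are supported on plaquettes at distance $r$.

Let $\tau''_t$ be the dynamics obtained by deleting some terms of $H'$ at distance at least $R$ from the plaquette of $a$. By Duhamel's formula, $\|\tau'_t(a)-\tau''_t(a)\|$ is at most the time integral of the norms of the commutators of $\tau''_s(a)$ with the deleted terms, as in [22, Section 3.4]. Applying the bound with $\mu+1$ and renaming the constants gives
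$$\|\tau'_t(a)-\tau''_t(a)\|\le C_\mu\|a\|e^{v_\mu|t|-\mu R}. \tag{2.1}$$

## 2.3 Frequency cutoff

For $0<\theta\le1$ define the submultiplicative norm
$$N_\theta(b)=\sup_{-\theta\le y\le\theta}\|e^{yH}be^{-yH}\|.$$
Let $a$ act on one spin. After $j$ commutators with terms of $H$, each resulting term is supported on at most $1+3j$ sites. Hence $\|\operatorname{ad}_H^k(a)\|\le(24J)^kk!\|a\|$, and
$$N_{\theta_0}(a)\le2\|a\|,\qquad\theta_0=1/(48J). \tag{2.2}$$

Fix a smooth function $0\le\chi\le1$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $\Omega\ge1$ put
$$b(w)=\int e^{-iwt-t^2}\tau_t(b)\,dt,\qquad b_\Omega=\frac1{2\pi}\int\chi(w/\Omega)\,b(w)\,dw=\int f_\Omega(t)\tau_t(b)\,dt,$$
where $f_\Omega(t)=(2\pi)^{-1}e^{-t^2}\int\chi(w/\Omega)e^{-iwt}dw$. This function is entire, and
$$\int|f_\Omega(t)|e^{\pi|t|}dt\le C,\qquad\int|f_\Omega(t+\tfrac i2)|e^{\pi|t|}dt\le Ce^{\Omega}. \tag{2.3}$$

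A shift of the contour gives $\|b(w)\|\le Ce^{-\theta|w|}N_\theta(b)$. Since $b=(2\pi)^{-1}\int b(w)\,dw$, we obtain
$$\|b-b_\Omega\|\le C\theta^{-1}e^{-\theta\Omega}N_\theta(b). \tag{2.4}$$
If $\tau_t(b)=e^{iwt}b$, then $b_\Omega=\chi_\Omega(w)b$, where $\chi_\Omega$ is the convolution of $\chi(\cdot/\Omega)$ with $(4\pi)^{-1/2}e^{-w^2/4}$. Thus
$$0<\chi_\Omega(w)\le e^{-(|w|-2\Omega)_+^2/4}. \tag{2.5}$$

## 2.4 Irreversible dynamics

We consider generators on $\mathcal A$ of Lindblad form,
$$\mathcal L_t(X)=i[H_{\rm eff}(t),X]+\sum_\alpha\Big(B_\alpha(t)^*XB_\alpha(t)-\tfrac12\{B_\alpha(t)^*B_\alpha(t),X\}\Big),$$
which depend continuously on $t$. The sum may be replaced by an integral. We extend $\mathcal L_t$ to $M_2\otimes\mathcal A$ as $\mathrm{id}\otimes\mathcal L_t$.

Writing $\omega(X)=\operatorname{Tr}(\omega X)$, states evolve by $\frac d{dt}\omega_t(X)=\omega_t(\mathcal L_tX)$. This evolution is completely positive and trace preserving. The *dissipation function* is
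$$\Gamma_t(X)=\mathcal L_t(X^*X)-\mathcal L_t(X^*)X-X^*\mathcal L_t(X)=\sum_\alpha\big|[X,B_\alpha(t)]\big|^2\ge0. \tag{2.6}$$

# 3 Gibbs states of two-dimensional lattice systems

## 3.1 Set up

Put
$$T=3\log L,\qquad\mathbb B=\{z\in\mathbb C:|\operatorname{Re}z|\le1,\ |\operatorname{Im}z|\le T\}.$$
Let $g$ be a positive multiple of $4$. The *cell* $(i,j)$ consists of the sites with $(i-1)g<x_1\le ig$ and $(j-1)g<x_2\le jg$. The cells with a given $i$ form *column* $i$. Distances between cells are measured in the indices $(i,j)$.

Let $H_0$ be the sum of the terms of $H$ whose plaquettes lie in a single cell. We group the other plaquettes into *seams*, according to their lower left corner $(x_1,x_2)$:

- the horizontal seam $(i,j)$ has $(i-1)g<x_1<ig$ and $x_2=jg$;
- the vertical seam $(i,j)$ has $x_1=ig$ and $(j-1)g<x_2\le jg$.

The vertical seams with a given $i$ form *line* $i$.

The order of the seams will matter. We list all horizontal seams first. Then we list the lines from left to right, and on each line we take the seams with even $j$ before those with odd $j$. Let $V_k$ be the sum of the terms in the $k$-th seam. Then $\|V_k\|\le Jg$ and $H=H_0+\sum_kV_k$.

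## 3.2 Factorization of the Gibbs weight

By a *layer* we mean a product of invertible operators, called gates, that have disjoint supports, each inside a block of $3\times3$ cells.

**Theorem 2.** *For every $p\ge1$ there is $C_p\ge1$ such that, if $g\ge C_p\log L$, there are entire $\mathcal A$-valued functions $F$ and $\tilde F$ with the following properties.*

*(i) $W=F(0)^*$ is unitary, and $e^{-zH}=We^{-zH_0}F(z)$ for all $z$.*

*(ii) $\tilde F(z)$ is a product of three layers. Its gates are entire, and unitary at $z=0$. On $\mathbb B$ the gates and their inverses have norm at most $e^{3Jg}$.*

*(iii) For $z\in\mathbb B$ we have $F(z)=\tilde F(z)E(z)$, where*
$$E(z)=\prod_k\Big(1+\sum_{R>g/4}X_{k,R}\Big),\qquad\sum_{k,R}e^R\|X_{k,R}\|\le e^{-pg},$$
*and $X_{k,R}=X_{k,R}(z)$ is supported on at most $CR^2$ sites.*

We first add a single seam. Let $h(t)=\pi^{-1/2}e^{-t^2}$ and
$$\kappa(t)=\operatorname{sgn}(t)\int_{|t|}^\infty h(u)\,du,\qquad m_z(t)=-i\kappa(t)-\int_0^zh(t+iw)\,dw.$$
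Let $V$ be one of the $V_k$, and let $H'$ be a sum of terms of $H$ outside this seam. Write $H'_s=H'+sV$ for $0\le s\le1$, and let $\tau^s$ be its dynamics. Define $G_s(z)$ by
$$\partial_sG_s(z)=G_s(z)Y_s(z),\qquad G_0(z)=1,\qquad Y_s(z)=\int m_z(t)\tau^s_t(V)\,dt. \tag{3.1}$$
Put $G=G_1$. Define $G^R$ in the same way, keeping only the terms of $H'$ contained in the $R$-neighborhood of the seam.

**Lemma 1.** *The function $G$ is entire, $G(0)$ is unitary, and*
$$e^{-z(H'+V)}=G(0)^*e^{-zH'}G(z). \tag{3.2}$$
*For $z\in\mathbb B$ and every $\mu>0$,*
$$\|G(z)^{\pm1}\|\le e^{3Jg},\qquad\|G(z)-G^R(z)\|\le C_\mu\,g\,e^{3Jg+v_\mu T-\mu R}. \tag{3.3}$$

*Proof.* The coefficient $Y_s(z)$ is entire in $z$, so $G$ is entire. Put
$$D_s=\int\kappa(t)\tau^s_t(V)\,dt,\qquad\hat V_s=\int h(t)\tau^s_t(V)\,dt.$$
Since $\kappa'=\delta_0-h$, integration by parts gives $V=\hat V_s-i[H'_s,D_s]$. Also $Y_s(0)=-iD_s$ with $D_s$ self-adjoint, so $G_s(0)$ is unitary.

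Consider $M_s=e^{zH'}G_s(0)e^{-zH'_s}$. Then $M_0=1$, and
$$\begin{aligned}
M_s^{-1}\partial_sM_s&=-ie^{zH'_s}D_se^{-zH'_s}-\int_0^ze^{wH'_s}Ve^{-wH'_s}dw\\
&=-iD_s-\int_0^ze^{wH'_s}\hat V_se^{-wH'_s}dw.
\end{aligned}$$
A shift of the contour gives $e^{wH'_s}\hat V_se^{-wH'_s}=\int h(t+iw)\tau^s_t(V)\,dt$. The right side is therefore $Y_s(z)$. Hence $M_s=G_s(z)$, which proves (3.2).

For $z=x+iy\in\mathbb B$ we have
$$m_z(t)=-i\kappa(t)-i\int_0^yh(t-u)\,du-\int_0^xh(t-y+iu)\,du.$$
The first two terms are purely imaginary, and the third has $L^1$ norm at most $e$. So the self-adjoint part of $Y_s(z)$ has norm at most $3Jg$. By Gronwall's inequality, the propagator of (3.1) over an interval of length $\ell$, and its inverse, have norm at most $e^{3Jg\ell}$. This gives the first bound in (3.3).

The same formula shows that $|m_z(t)|\le Ce^{-(|t|-T)_+^2}$. By (2.1), applied to each term of $V$, the truncation changes $Y_s(z)$ by at most $C_\mu g\,e^{v_\mu T-\mu R}$, after enlarging $C_\mu$. Duhamel's formula gives the second bound. $\square$

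*Proof of Theorem 2.* Apply Lemma 1 with $V=V_k$ and $H'=H_0+\sum_{l<k}V_l$, and call the resulting functions $F_k$ and $F_k^R$. Iterating (3.2) proves (i) with $F=F_1F_2\cdots$.

The operator $F_k^R$ is supported in the $R$-neighborhood of its seam. The order of the seams restricts its support further:

- for a horizontal seam in column $i$, it is supported in column $i$;
- for a seam on line $i$, it is supported in the columns $1,\dots,i+1$.

Indeed, at that stage no term of the Hamiltonian joins the stated region to its complement.

Put $\tilde F_k=F_k^{g/4}$ and $\tilde F=\tilde F_1\tilde F_2\cdots$. The gates of the horizontal seams have disjoint supports. So do gates on different lines, and gates on one line whose indices $j$ have the same parity. Thus $\tilde F$ is the product of a horizontal layer, an even layer and an odd layer. Lemma 1 applies to each gate, which proves (ii).

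For (iii), let $\tilde F_{>k}=\tilde F_{k+1}\tilde F_{k+2}\cdots$ and
$$X_{k,R}=\tilde F_{>k}^{-1}\,\tilde F_k^{-1}\big(F_k^R-F_k^{R-1}\big)\,\tilde F_{>k},\qquad R>g/4.$$
Since $F_k^R=F_k$ for large $R$, we have $F_k\tilde F_{>k}=\tilde F_k\tilde F_{>k}(1+\sum_RX_{k,R})$. Downward induction on $k$ gives the product formula.

We now count the gates that do not cancel in the conjugation by $\tilde F_{>k}$. For a horizontal seam in column $i$, they belong to column $i$ or to the lines $i-1$ and $i$. For a seam on line $i$, they belong to the lines $i$ and $i+1$. In both cases they lie within distance $CR$ of the seam, so there are at most $CR/g$ of them. Each multiplies the norm by at most $e^{6Jg}$.

Therefore $X_{k,R}$ is supported on at most $CR^2$ sites. Using (3.3) and $g<4R$, we find
$$\|X_{k,R}\|\le C_\mu\,g\,L^{3v_\mu}e^{(C_1-\mu)R},$$
where $C_1$ depends only on $J$. Choose $\mu=C_1+2+4(p+1)$. There are at most $2L^2$ seams, so
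$$\sum_{k,R}e^R\|X_{k,R}\|\le2C_\mu\,g\,L^{2+3v_\mu}e^{-(p+1)g}.$$
This is at most $e^{-pg}$ when $g\ge C_p\log L$ and $C_p$ is large enough. $\square$

## 3.3 Commutation of locally thermal operators

From now on $g$ is the least multiple of $4$ with $g\ge C_p\log L$. We fix $p$ in Lemma 2 and the constant $C_*$ below in Lemma 3.

The operator $\xi=\rho^{1/2}$ commutes with $H$ and satisfies $b\xi=\xi\pi(b)$ for all $b$. We consider approximate solutions of these equations.

**Definition 1.** An operator $\xi\in\mathcal A$ is *locally thermal* if $\|\xi\|_2\le1$, $\|[H,\xi]\|_2\le1/L$, and
$$\|b\xi-\xi\pi(b)\|_2\le\exp(-C_*\log^2L) \tag{3.4}$$
whenever $b=WaW^*$ with $a$ supported in one cell and $\|a\|\le1$.

**Theorem 3.** *The constants $p$ and $C_*$ can be chosen so that any two locally thermal operators satisfy*
$$\|\xi\eta-\eta\xi\|_1\le C/L.$$

We split the proof into three lemmas. Regard $\mathcal A$, with the norm $\|\cdot\|_2$, as a Hilbert space $\mathfrak h=\bigotimes_c\mathfrak h_c$, with one factor for each cell. Let $\sigma_c$ be the Gibbs state of the isolated cell $c$ and put $\phi_c=\sigma_c^{1/2}$. The unit vector $\phi=\bigotimes_c\phi_c$ is proportional to $e^{-H_0/2}$.

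Let $P_c$ be the orthogonal projection onto $\phi_c$ in the factor $\mathfrak h_c$. For a set $A$ of cells, put $P_A=\prod_{c\in A}P_c$, and let $A^+$ be the set of cells within distance $12$ of $A$.

Define linear maps on $\mathfrak h$ by
$$S(z)\zeta=F(\bar z)^*\,\zeta\,F(\tfrac12-z),\qquad\tilde S(z)\zeta=\tilde F(\bar z)^*\,\zeta\,\tilde F(\tfrac12-z).$$
They are invertible and entire in $z$. Theorem 2(i) and its adjoint give, for $Q\in\mathcal A$,
$$S(z)\big(e^{-zH_0}Qe^{-(1/2-z)H_0}\big)=e^{-zH}\,WQW^*\,e^{-(1/2-z)H}. \tag{3.5}$$
In particular, $S(z)\phi$ does not depend on $z$.

Let $\mathbb B_+=\{z\in\mathbb B:0\le\operatorname{Re}z\le\frac12\}$. By Theorem 2(iii),
$$\|S(z)\tilde S(z)^{-1}-1\|\le5e^{-pg},\qquad z\in\mathbb B_+. \tag{3.6}$$
Theorem 2(ii) gives the following property for $z\in\mathbb B_+$.

**(P)** If a linear map $O$ on $\mathfrak h$ acts on a set of $n$ cells, then $\tilde S(z)^{\pm1}O\tilde S(z)^{\mp1}$ acts on the cells within distance $6$ of that set. Its norm is at most $e^{Cgn}\|O\|$, with $C$ independent of $p$.

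Put $e_c(z)=\tilde S(z)P_c\tilde S(z)^{-1}$ and $e_c=e_c(0)$. For fixed $z$ these are commuting idempotents of norm at most $e^{Cg}$. Let
$$\mathcal V_A=\{\psi:e_c\psi=\psi\text{ for all }c\in A\}=\tilde S(0)P_A\mathfrak h,$$
and let $\Pi_A$ be the orthogonal projection onto $\mathcal V_A$. This space is the kernel of $\sum_{c\in A}|1-e_c|^2$. Hence $\Pi_A$ acts on the cells within distance $6$ of $A$.

**Lemma 2.** *If $p$ is large enough, then for every set $A$ of cells, every $\psi\in\mathcal V_{A^+}$ and every $z\in\mathbb B_+$,*
$$\|\tilde S(z)P_A\tilde S(z)^{-1}\psi-\psi\|_2\le\|\psi\|_2/L.$$

*Proof.* The constants in this proof do not depend on $p$. Write $\tilde S=\tilde S(0)$ and $c^+=\{c\}^+$.

The idempotent $e_c(z)$ fixes $\tilde S(z)\phi$. Since $S(z)\phi=S(0)\phi$, estimate (3.6) gives
$$\|(e_c(z)-1)\tilde S\phi\|_2\le e^{(C-p)g}\|\tilde S\phi\|_2. \tag{3.7}$$
We first extend this from one vector to all of $\mathcal V_{c^+}$.

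By (P), the map $D=\tilde S^{-1}(e_c(z)-1)\tilde S$ acts on $c^+$. Let $\phi_+=\bigotimes_{c'\in c^+}\phi_{c'}$ and $\lambda=\|D\phi_+\|_2$. If $\lambda>0$, there is a rank-one map $O'$ on $c^+$ of norm $1/\lambda$ that sends $D\phi_+$ to $\phi_+$. Then
$$\tilde S\phi=\tilde SO'\tilde S^{-1}\,(e_c(z)-1)\tilde S\phi,$$
so (P) and (3.7) imply $\lambda\le e^{(C-p)g}$.

Let $O$ be the map on $c^+$ that sends $\phi_+$ to $D\phi_+$ and vanishes on the orthogonal complement of $\phi_+$. It has norm $\lambda$, and $e_c(z)-1$ agrees with $\tilde SO\tilde S^{-1}$ on $\mathcal V_{c^+}$. Therefore
$$r_c:=(e_c(z)-1)\Pi_{c^+}\quad\text{satisfies}\quad\|r_c\|\le e^{(C-p)g}.$$

Write $e_c(z)=e'_c+r_c$. Both summands act within distance $18$ of $c$. The map $e'_c$ has norm at most $e^{Cg}$, and it fixes $\psi$ when $c\in A$.

The factors of $\tilde S(z)P_A\tilde S(z)^{-1}=\prod_{c\in A}e_c(z)$ commute. We order them by the class of $c$ modulo $37$ in both coordinates. This gives $37^2$ rounds, each consisting of maps on disjoint sets of cells.

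Expand the product, and consider the term in which $r_c$ is chosen exactly for $c\in I$. Call a factor *affected* if it is one of these $r_c$, or if its cells overlap those of an affected factor from an earlier round. The number of rounds is bounded, so at most $C|I|$ factors are affected. The other factors can be moved so that they act first, and they fix $\psi$.

The term therefore has norm at most $e^{(C-p)g|I|}\|\psi\|_2$, and it equals $\psi$ when $I$ is empty. The sum over nonempty $I$ is at most
$$\big((1+e^{(C-p)g})^{L^2}-1\big)\|\psi\|_2.$$
Since $g\ge\log L$, any $p\ge C+4$ suffices. $\square$

We fix such a $p$. Then $g\le C\log L$ and $e^{-pg}\le L^{-4}$.

Let $A_1$ consist of the columns $i$ with $\lceil i/36\rceil$ odd, and let $A_2$ consist of the remaining columns. Each $A_j^+$ is a union of strips that are at most $60$ columns wide and are separated by $12$ columns.

**Lemma 3.** *If $C_*$ is large enough, then for every locally thermal $\xi$ and each $A\in\{A_1,A_2\}$ there is $\psi\in\mathcal V_{A^+}$ with $\|\psi-\xi\|_2\le C/L$.*

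*Proof.* Put $\xi'=\tilde S(0)S(0)^{-1}\xi$. By (3.6), $\|\xi'-\xi\|_2\le C/L$.

Write $\xi=WQW^*e^{-H/2}$, so that $S(0)^{-1}\xi=Qe^{-H_0/2}$. Fix a cell $c$ with an orthonormal basis $\{|u\rangle\}$, and put $a_{uv}=\sigma_c^{1/2}|u\rangle\langle v|$. Then $\sum a_{uv}^*a_{uv}=1$, and
$$P_c(Qe^{-H_0/2})=\sum_{u,v}a_{uv}^*Qa_{uv}\,e^{-H_0/2}.$$
With $b_{uv}=Wa_{uv}W^*$, equation (3.5) at $z=0$ gives
$$S(0)(1-P_c)S(0)^{-1}\xi=\sum_{u,v}b_{uv}^*\big(b_{uv}\xi-\xi\pi(b_{uv})\big).$$
The sum has at most $e^{Cg^2}$ terms. By (3.4) and (3.6),
$$\varepsilon:=\max_c\|(1-e_c)\xi'\|_2\le\exp\big((C-C_*)\log^2L\big).$$

Let $X$ be a rectangle of cells of width at most $60$, and put $\Delta(X)=\|\xi'-\Pi_X\xi'\|_2$. Split $X$ into a middle band $X_0$ of $12$ rows and two remaining rectangles $X_1,X_2$, each of at most half the height. If $X$ has fewer than $12$ rows, take $X_0=X$.

The projections $\Pi_{X_1}$ and $\Pi_{X_2}$ act on disjoint sets of cells, so they commute. The map $e_{X_0}=\prod_{c\in X_0}e_c$ commutes with every $e_c$. Hence $e_{X_0}\Pi_{X_1}\Pi_{X_2}\xi'\in\mathcal V_X$.

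Since $X_0$ has a bounded number of cells, $\|e_{X_0}\|\le e^{Cg}$, and a telescoping sum gives $\|(1-e_{X_0})\xi'\|_2\le e^{Cg}\varepsilon$. It follows that
$$\Delta(X)\le e^{Cg}\big(\varepsilon+\Delta(X_1)+\Delta(X_2)\big).$$
This recursion has depth at most $1+\log_2L$, so $\Delta(X)\le\varepsilon\exp(C\log^2L)$.

The projections of the different strips of $A^+$ commute as well. Thus
$$\|\xi'-\Pi_{A^+}\xi'\|_2\le L\,\varepsilon\exp(C\log^2L),$$
which is at most $1/L$ for large $C_*$. Take $\psi=\Pi_{A^+}\xi'$. $\square$

**Lemma 4.** *Let $\xi$ be locally thermal and $A\in\{A_1,A_2\}$. There is $X=WQW^*$, with $Q$ supported outside $A$, such that*
$$\|Xe^{-H/2}-\xi\|_2\le C/L,\qquad\|e^{-H/2}X-\xi\|_2\le C/L.$$

*Proof.* Take $\psi$ from Lemma 3 and define the entire function $Q(z)$ by
$$e^{-zH_0}Q(z)e^{-(1/2-z)H_0}=P_A\tilde S(z)^{-1}\psi.$$
The right side has the tensor factor $\phi_c$ in every cell $c\in A$. Hence $Q(z)$ is supported outside $A$.

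Put $X(z)=WQ(z)W^*$. By (3.5),
$$\xi(z):=e^{-zH}X(z)e^{-(1/2-z)H}=S(z)P_A\tilde S(z)^{-1}\psi.$$
Lemmas 2 and 3, together with (3.6), give $\|\xi(z)-\xi\|_2\le C/L$ on $\mathbb B_+$.

The map $\mathcal D=[H,\cdot\,]$ is self-adjoint on $\mathfrak h$, with $\|\mathcal D\|\le2JL^2$ and $\|\mathcal D\xi\|_2\le1/L$. We have
$$X(z)e^{-H/2}=e^{z\mathcal D}\xi(z),\qquad e^{-H/2}X(z)=e^{(z-1/2)\mathcal D}\xi(z). \tag{3.8}$$
Consequently, for $|t|\le T$,
$$\|X(it)e^{-H/2}-\xi\|_2+\|e^{-H/2}X(\tfrac12+it)-\xi\|_2\le C(1+|t|)/L. \tag{3.9}$$

Let $k(z)=k_0e^{-\cos z}$, where $k_0\le C$ is chosen so that $\int_{-T}^Tk(it)\,dt=1$. For $0\le x\le\frac12$ we have $|k(x+it)|\le Ce^{-(\cosh t)/2}$. Define
$$X=\int_{-T}^Tk(it)X(it)\,dt.$$
The first claim follows directly from (3.9).

For the second claim, apply Cauchy's theorem on $\mathbb B_+$ to $k(z)\big(e^{-H/2}X(z)-\xi\big)$. The left side of the rectangle gives $e^{-H/2}X-\xi$, up to a phase. The right side contributes at most $C/L$ by (3.9). By (3.8) and $\cosh T\ge L^3/2$, the horizontal sides contribute at most $C\exp(JL^2-L^3/4)\le C/L$. $\square$

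*Proof of Theorem 3.* Apply Lemma 4 to $\xi$ with $A_1$ and to $\eta$ with $A_2$, and call the results $X$ and $Y$. They commute, because $W^*XW$ and $W^*YW$ have disjoint supports. Therefore
$$(e^{-H/2}X)(Ye^{-H/2})=(e^{-H/2}Y)(Xe^{-H/2}).$$
By the inequality $\|\zeta\zeta'\|_1\le\|\zeta\|_2\|\zeta'\|_2$, the left side is within $C/L$ of $\xi\eta$ in trace norm. Likewise the right side is within $C/L$ of $\eta\xi$. $\square$

# 4 Loss of quantum information under thermal dynamics

## 4.1 Set up

We assume that the bath preserves the Gibbs state and acts on every spin.

**Assumption 1.** There is a constant $K$ such that the following hold for every $t\ge0$.

1. $\rho(\mathcal L_tX)=0$ for all $X\in\mathcal A$.
2. There is a probability measure $\nu_t$ on the unitaries of $\mathcal A$ that commute with $H$, with the following property. For every single-spin operator $a$ with $\|a\|\le1$ and every $0<\epsilon<1$, there is $a'\in\mathcal A$ with $\|a-a'\|\le\epsilon$ and
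$$\int\big|[X,U^*a'U]\big|^2d\nu_t(U)\le(L/\epsilon)^K\,\Gamma_t(X),\qquad X\in M_2\otimes\mathcal A. \tag{4.1}$$

**Example 1.** Let the bath couple to a fixed basis of operators $a$ at every spin, with rates $\gamma(w)\ge\gamma_0e^{-K_0|w|}$. The Metropolis and Glauber rates satisfy this bound. It suffices to check (4.1) on the basis. By (2.2) and (2.4) we may take $a'=a_\Omega$ with $\Omega=C\log(2/\epsilon)$.

The generator of [8] preserves $\rho$. With energy width equal to the temperature, its jump operators are a constant times $\sqrt{\gamma(w)}\,a(w)$, $w\in\mathbb R$. The Cauchy-Schwarz inequality gives
$$\big|[X,a_\Omega]\big|^2\le C\Omega e^{2K_0\Omega}\,\Gamma(X).$$
So (4.1) holds with $\nu$ concentrated at the identity.

The Davies generator [10] also preserves $\rho$. Its jump operators are $\sqrt{\gamma(w)}\,a^{[w]}$, where $\tau_t(a)=\sum_we^{iwt}a^{[w]}$. Let $\nu$ be the Haar measure on the closure of $\{e^{itH}:t\in\mathbb R\}$. The left side of (4.1) is then $\sum_w\chi_\Omega(w)^2|[X,a^{[w]}]|^2$. By (2.5) this is at most $Ce^{2K_0\Omega}\Gamma(X)$.

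In either case one may add $i[H,\cdot\,]$, or any other generator that preserves $\rho$, since this does not decrease $\Gamma$.

Put $\hat\rho=\frac12 1\otimes\rho$. For a faithful state $\omega$ on $M_2\otimes\mathcal A$, write $\xi=\omega^{1/2}$ and $\alpha_t(b)=\omega^{-it}b\,\omega^{it}$. We measure the departure of $\omega$ from equilibrium by the seminorm
$$d(b)=\sup_{t\in\mathbb R}e^{-\pi|t|}\big\|\big(\tau_t(b)-\alpha_t(b)\big)\xi\big\|_2\le2\|b\|,\qquad b\in\mathcal A.$$
At each spin we fix the orthogonal basis of Weyl unitaries.

## 4.2 Entropy production

**Lemma 5.** *Let $\omega_0\ge\hat\rho/L$ and $e^{-L}\le\delta\le1/L$. There are a time $t_1\le\delta^{-C}$ and a unitary $U\in\mathcal A$ such that the state $\omega=U\omega_{t_1}U^*$ satisfies $d(a)\le\delta$ for every single-spin Weyl unitary $a$.*

*Proof.* Positivity and stationarity give $\omega_t\ge\hat\rho/L$ for all $t$. Write the spectral decompositions as $\hat\rho=\sum_ir_iR_i$ and $\omega_t=\sum_jw_jR'_j$. The numbers $\lambda_{ij}=\log(r_i/w_j)$ satisfy $|\lambda_{ij}|\le CL^2$.

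For $s>0$ consider
$$j_s(t)=\max_{X\in M_2\otimes\mathcal A}\big\{2\operatorname{Re}\omega_t(X)-s\,\omega_t(X^*X)-\hat\rho(XX^*)\big\}.$$
The unique maximizer $X_s$ solves $sX\omega_t+\hat\rho X=\omega_t$. Hence
$$X_s=\sum_{i,j}\frac{R_iR'_j}{s+e^{\lambda_{ij}}},\qquad j_s(t)=\omega_t(X_s).$$
Integration over $s$ gives the relative entropy:
$$\int_0^\infty\Big(j_s(t)-\frac1{1+s}\Big)ds=\operatorname{Tr}\omega_t(\log\omega_t-\log\hat\rho)\in[0,CL^2].$$

To differentiate $j_s(t)$ we may hold the maximizer fixed. Adding the vanishing term $-\hat\rho(\mathcal L_t(X_sX_s^*))$, we get
$$j_s'(t)=2\operatorname{Re}\omega_t(\mathcal L_tX_s)-s\,\omega_t\big(\mathcal L_t(X_s^*X_s)\big)-\hat\rho\big(\mathcal L_t(X_sX_s^*)\big).$$
Now insert (2.6). The terms without $\Gamma_t$ form the first variation at $X_s$ in the direction $\mathcal L_tX_s$, so they sum to zero. Thus
$$j_s'(t)=-s\,\omega_t(\Gamma_t(X_s))-\hat\rho(\Gamma_t(X_s^*))\le-s\,\omega_t(\Gamma_t(X_s)).$$

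Put $s=e^y$ and
$$Z_y=sX_s=\sum_{i,j}\frac{R_iR'_j}{1+e^{\lambda_{ij}-y}}.$$
Integrating over $s>0$ and $0\le t\le t_0$, we find a time $t_1\le t_0$ at which
$$\int\omega_{t_1}(\Gamma_{t_1}(Z_y))\,dy\le CL^2/t_0.$$

Apply (4.1) at this time, with $\epsilon=\delta/4$, to each of the at most $CL^2$ single-spin Weyl unitaries, and add the inequalities. Choose $U$ for which the resulting sum does not exceed its mean. Since $U$ commutes with $\hat\rho$, passing to $\omega=U\omega_{t_1}U^*$ conjugates $Z_y$ by $U$. From now on $Z_y$ refers to $\omega$. For all the approximants $a'$,
$$\int\|[a',Z_y]\xi\|_2^2\,dy\le CL^4(4L/\delta)^K/t_0. \tag{4.2}$$

The formula for $Z_y$ also gives $\|[a',Z_y]\|\le e^{CL^2-|y|}$. Use this bound for $|y|>C'L^2$ with $C'$ large, and use (4.2) and the Cauchy-Schwarz inequality on the remaining interval. With $t_0=\delta^{-C}$ and $C$ large, we obtain
$$\int\|[a',Z_y]\xi\|_2\,dy\le\delta/2. \tag{4.3}$$

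The function $\partial_y(1+e^{\lambda-y})^{-1}$ is a logistic density, with Fourier transform $e^{it\lambda}\pi t/\sinh\pi t$. Therefore the unitary $u_t=\hat\rho^{\,it}\omega^{-it}$ satisfies
$$\frac{\pi t}{\sinh\pi t}\,[a',u_t]=\int e^{ity}\,\partial_y[a',Z_y]\,dy=-it\int e^{ity}[a',Z_y]\,dy.$$
By (4.3), $\|[a',u_t]\xi\|_2\le e^{\pi|t|}\delta/2$. Replacing $a'$ by $a$ costs at most $\delta/2$. Finally, multiplication by $\hat\rho^{-it}$ on the left and by $\omega^{it}$ on the right shows that
$$\|[a,u_t]\xi\|_2=\|(\tau_t(a)-\alpha_t(a))\xi\|_2.\qquad\square$$

**Lemma 6.** *Let $\omega$ be the state of Lemma 5 and put $\theta=\theta_0/2$. If $b$ is supported on $m$ spins, then*
$$d(b)\le C^m\delta^\theta\|b\|. \tag{4.4}$$
*For every $b\in\mathcal A$ and $\Omega\ge1$,*
$$\|b_\Omega\xi-\xi\pi(b_\Omega)\|_2\le Ce^\Omega\big(d(b)+d(b^*)\big). \tag{4.5}$$

*Proof.* Shifts of the contour give the identities
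$$\int f_\Omega(s)\alpha_{t+s}(b)\,ds\;\xi=\xi\int f_\Omega(s+\tfrac i2)\alpha_{t+s}(b)\,ds, \tag{4.6}$$
$$\pi(b_\Omega)=\int f_\Omega(s+\tfrac i2)\tau_s(b)\,ds.$$
Take $t=0$ and replace $\alpha_s$ by $\tau_s$ on both sides of (4.6). By (2.3), the errors are at most $Cd(b)$ and $Ce^\Omega d(b^*)$. This proves (4.5).

Now let $b$ be a product of $m$ single-spin Weyl unitaries, and let $a$ be one more. With $Y=\tau_t(a)-\alpha_t(a)$,
$$\big(\tau_t(ab)-\alpha_t(ab)\big)\xi=\alpha_t(a)\big(\tau_t(b)-\alpha_t(b)\big)\xi+Y\tau_t(b)\xi.$$
By (2.2)–(2.4), the vector $\tau_t(b)\xi$ differs from the left side of (4.6) by at most
$$C2^me^{-\theta_0\Omega}+Ce^{\pi|t|}d(b).$$
The right side of (4.6) is $\xi$ multiplied on the right by an operator of norm at most $Ce^\Omega$. Since $\|Y\|\le2$ and $\|Y\xi\|_2\le e^{\pi|t|}\delta$, we obtain
$$d(ab)\le C\,d(b)+C2^me^{-\theta_0\Omega}+Ce^\Omega\delta.$$

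Choose $e^\Omega=\delta^{-1/2}$. Induction on $m$ proves (4.4) for such products. A general operator on $m$ spins is a combination of at most $q^{2m}$ of them, with coefficients bounded by its norm. $\square$

## 4.3 Long-time behavior

Write $\xi=\sum_{k,l=1}^2|k\rangle\langle l|\otimes\xi_{kl}$.

**Lemma 7.** *Take $\delta=\exp(-C_2\log^4L)$ in Lemma 5, with $C_2$ large enough. Then the four operators $\xi_{kl}$ are locally thermal.*

*Proof.* The operators $H$, $b$ and $\pi(b)$ in Definition 1 act trivially on the reference qubit. So it suffices to prove the estimates for $\xi$ itself. We have $\|\xi\|_2=1$.

Since $H_\Omega=\chi_\Omega(0)H$, inequality (4.5) with $\Omega=1$ and (4.4) give
$$\|[H,\xi]\|_2\le C\,d(H)\le CL^2\delta^\theta\le1/L.$$

Let $b=WaW^*$ with $a$ supported in one cell and $\|a\|\le1$. For real $|y|\le1$, Theorem 2(i) gives
$$e^{yH}be^{-yH}=F(y)^{-1}\,e^{yH_0}ae^{-yH_0}\,F(y).$$
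The middle factor is supported in the same cell and has norm at most $e^{2Jg^2}$. By Theorem 2(ii) and (iii), it follows that $N_1(b)\le\exp(C\log^2L)$.

The cutoff commutes with $\pi$. Apply (2.4) with exponent $\frac12$ to $b$ and to $\pi(b)$, and then use (4.5). This yields
$$\|b\xi-\xi\pi(b)\|_2\le\exp(C\log^2L-\Omega/2)+Ce^\Omega\big(d(b)+d(b^*)\big). \tag{4.7}$$

To estimate $d(b)$, write
$$b=E(0)^*\,\tilde F(0)^*a\tilde F(0)\,E(0).$$
The middle factor $\tilde F(0)^*a\tilde F(0)$ has norm at most one and is supported on at most $Cg^2$ spins.

Expand $E(0)$ in monomials $X_{k_1,R_1}\cdots X_{k_n,R_n}$. By Theorem 2(iii), the sum of their norms, weighted by $e^{R_1+\dots+R_n}$, is at most $2$. Let $R_0\ge g$. The monomials with $\sum_iR_i>R_0$ have total norm at most $2e^{-R_0}$. Each of the others is supported on at most $C\sum_iR_i^2\le CR_0^2$ spins. Hence (4.4) gives
$$d(b)+d(b^*)\le Ce^{-R_0}+e^{CR_0^2}\delta^\theta. \tag{4.8}$$

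In (4.7) take $\Omega$ to be a large multiple of $\log^2L$. In (4.8) take $R_0=2\Omega$, and then choose $C_2$ so that the second term is at most $e^{-R_0}$. The right side of (4.7) is then at most $\exp(-C_*\log^2L)$. $\square$

*Proof of Theorem 1.* Suppose first that $\omega_0\ge\hat\rho/L$. By Lemmas 5 and 7 there are a time $t_1\le\exp(C\log^4L)$ and a unitary $U\in\mathcal A$ such that the square root $\xi$ of $\omega=U\omega_{t_1}U^*$ has locally thermal entries. These entries satisfy
$$(\omega^{\mathsf T})_{kl}=\sum_m\xi_{lm}\xi_{mk},\qquad\big((\xi^{\mathsf T})^2\big)_{kl}=\sum_m\xi_{mk}\xi_{lm}.$$
Theorem 3 therefore gives
$$\|\omega^{\mathsf T}-(\xi^{\mathsf T})^2\|_1\le C/L.$$
The operator $\xi^{\mathsf T}$ is self-adjoint, so its square is positive. Since $\operatorname{Tr}\omega^{\mathsf T}=1$, it follows that $\|\omega^{\mathsf T}\|_1\le1+C/L$.

Channels on the lattice commute with the partial transpose and do not increase the trace norm. This applies both to conjugation by $U^*$ and to the evolution after $t_1$. Hence (1.1) holds for all $t\ge t_1$.

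For an arbitrary initial state, apply this result to $(1-L^{-1})\omega_0+L^{-1}\hat\rho$. That state evolves into $(1-L^{-1})\omega_t+L^{-1}\hat\rho$, so (1.1) follows with a larger constant.

Finally, let $\Psi$ be a maximally entangled vector of two qubits. Encode one of them, evolve for time $t$, decode, and call the resulting two-qubit state $\omega'$. The partial transpose of $|\Psi\rangle\langle\Psi|$ has operator norm $\frac12$. The entanglement fidelity is therefore
$$\langle\Psi|\omega'|\Psi\rangle\le\tfrac12\|(\omega')^{\mathsf T}\|_1\le\tfrac12\|\omega_t^{\mathsf T}\|_1\le\tfrac12+C/L.\qquad\square$$

**Remark 1.** The dimension enters at two points. In Theorem 2, a seam has norm $O(g)$ and an error of range $R$ meets only $O(R/g)$ later gates. The error is then amplified by $e^{CR}$, which the Lieb-Robinson bound absorbs. In Lemma 3, a strip can be cut in two by removing a bounded number of cells. Both facts fail in three dimensions, where self-correction is possible [3].
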